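# Global stability of weak shocks and Riemann solutions for the isentropic Navier–Stokes equations with constant viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional isentropic Navier–Stokes equations with constant viscosity and any adiabatic exponent $\gamma\ge1$. We prove that viscous shocks of strength at most $\varepsilon_0(\gamma)$ are contractive, up to a shift, under arbitrarily large perturbations. We then treat every Riemann solution without vacuum made of such shocks and of rarefactions of any strength. The associated viscous wave pattern attracts all $H^1$ data with the given end states, and the Riemann solution is stable uniformly in the viscosity. The threshold $\varepsilon_0$ does not depend on the data.

## 1. Introduction

In Lagrangian coordinates the equations are

$$v_t=u_x,\qquad u_t+p(v)_x=\nu\Big(\frac{u_x}{v}\Big)_x,\qquad p(v)=v^{-\gamma},\quad\gamma\ge1, \tag{1.1}$$

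with end states $U_\pm=(v_\pm,u_\pm)$, $v_\pm>0$, at $x=\pm\infty$. We take $\nu=1$ except in Corollary 3. A classical problem, going back to Matsumura and Nishihara (see the survey [17]), is to show that every solution approaches the wave pattern predicted by the Riemann problem for the Euler equations.

### Previous results

*Rarefactions.* For rarefaction waves the problem is solved for arbitrary data [19].

*Shocks, small perturbations.* The stability of viscous shocks goes back to [18]; see [16, 11] for large amplitudes. Kang, Vasseur and Wang [15] treated a weak shock together with a weak rarefaction. Han, Kang and Kim [10] treated two weak shocks.

*Shocks, large perturbations.* Wang, Zhao and Zou [22] allowed large oscillations with small $L^2$ norm. The best time-asymptotic result for (1.1) with $\gamma>1$ is due to Zhang and Zhao [23]. They treat a single shock and large $H^1$ data, provided the shock strength is below a threshold that *depends on the data*. They also announce extensions to composite waves. Their theorem does not show that any fixed shock is globally stable.

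*Contraction and inviscid limits.* Kang and Vasseur [13, 14] proved a weighted contraction for arbitrary perturbations of weak shocks when the viscosity coefficient is proportional to $v^{-\alpha}$, with
$$\gamma>1,\qquad 0<\alpha\le\gamma\le\alpha+1 .$$
They deduced stability and uniqueness of Euler shocks among inviscid limits, and the small-BV theory [7] builds on their method. Their condition excludes constant viscosity. Eo, Eun, Kang and Oh [9] reached constant viscosity for the isothermal gas $\gamma=1$. For constant viscosity and $\gamma>1$, inviscid limits exist by Chen and Perepelitsa [6], but no contraction estimate was available; see the discussion in [23].

### Results

Fix a smooth function $U^\flat$ equal to $U_\pm$ for $\pm x\ge1$. We call data *admissible* if $(v_0,u_0)-U^\flat\in H^1(\mathbb R)$ and $\inf v_0>0$.

We use the standard local theory (see e.g. [20, 23]). Admissible data give a unique maximal solution on $[0,T_*)$ such that, for every $T<T_*$,
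$$(v,u)-U^\flat\in C([0,T];H^1),\qquad u_{xx}\in L^2(0,T;L^2),\qquad \inf_{[0,T]\times\mathbb R}v>0 .$$
If $T_*<\infty$, then $\|(v,u)-U^\flat\|_{H^1}+\|1/v\|_\infty$ is unbounded. Global existence is known [20] and is also recovered in Section 5.

The effective velocity [21, 5] is $h=u-(\ln v)_x$. It satisfies $h_t=-p(v)_x$. Write $U=(v,h)$ and
$$\eta\big(U\,|\,(V,H)\big)=\tfrac12(h-H)^2+Q(v|V),\qquad Q(v|V)=\int_V^v\big(p(V)-p(s)\big)\,ds .$$
The *strength* of a shock is $\varepsilon=1-p_{\min}/p_{\max}$, where $p_{\min}<p_{\max}$ are the pressures on its two sides.

**Theorem 1 (contraction).** *For every $\gamma\ge1$ there is $\varepsilon_0=\varepsilon_0(\gamma)>0$ with the following property. Let $(\tilde v,\tilde u)(x-\sigma t)$ be a viscous shock from $U_-$ to $U_+$ of strength at most $\varepsilon_0$. Put*
$$\tilde p=p(\tilde v),\qquad \tilde h=\tilde u-(\ln\tilde v)',\qquad \tilde U=(\tilde v,\tilde h),\qquad a=(p_{\max}/\tilde p)^{4/3}.$$
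*For all admissible data there is $X\in C^1([0,\infty))$, with $X(0)=0$ and $\dot X/\sigma\ge\frac14$, such that for a.e. $t>0$*
$$\frac{d}{dt}\int a(x-X)\,\eta\big(U\,|\,\tilde U(x-X)\big)\,dx\le-c\,\frac{(\dot X-\sigma)^2}{|\dot X|}-c\int\Big|\partial_x\sqrt{\frac{p(v)}{\tilde p(x-X)}}\Big|^2dx .$$
*Here $c>0$ depends only on $\gamma$ and $U_\pm$.*

Now suppose the Riemann solution with end states $U_\pm$ has no vacuum. It consists of a 1-wave from $U_-$ to a state $U_m=(v_m,u_m)$ and a 2-wave from $U_m$ to $U_+$. An absent wave counts as a rarefaction of zero amplitude. Let $U^0$ be the Riemann datum. If the $i$-th wave is a shock, let $\sigma_i$ be its speed, so that $\sigma_1<0<\sigma_2$. Given curves with $X_i/\sigma_i>0$, let $U^X$ be the Riemann solution with each shock moved from $x=\sigma_it$ to $x=X_i(t)$.

**Theorem 2 (global stability).** *Assume that each shock of the Riemann solution has strength at most $\varepsilon_0(\gamma)$. The rarefactions may have any strength. For all admissible data the solution of (1.1) is global, and there are $C^1$ curves $X_i$, one for each shock, with $X_i/\sigma_i>0$ and $\dot X_i/\sigma_i\ge\frac14$, such that the following hold.*

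**(a)** *Let $E_0=\int\eta(U(0)|U^0)\,dx$. With $C$ depending only on $\gamma$ and $U_\pm$, for all $t>0$,*
$$\int\eta\big(U(t)\,|\,U^X(t)\big)\,dx\le C(1+E_0),\qquad |X_i(t)-\sigma_it|\le C\big(1+E_0+\sqrt{t(1+E_0)}\big).$$

**(b)** *The volume $v$ is bounded above and away from zero uniformly in time, $\dot X_i(t)\to\sigma_i$, and*
$$\lim_{t\to\infty}\ \sup_x\big|(v,u)(t,x)-\big(\mathcal W_1+\mathcal W_2-U_m\big)(t,x)\big|=0 .$$
*Here $\mathcal W_i$ is either the centered rarefaction or the viscous shock profile evaluated at $x-X_i(t)$.*

**Corollary 3 (inviscid limit).** *Let the Riemann solution be as in Theorem 2. Let $(v^\nu,u^\nu)$ solve (1.1) with viscosity $\nu$ and admissible data. Put $h^\nu=u^\nu-\nu(\ln v^\nu)_x$ and assume*
$$\mathcal E:=\limsup_{\nu\to0}\int\eta\big((v^\nu,h^\nu)(0)\,|\,U^0\big)\,dx<\infty .$$
*For every locally integrable distributional limit $(v,u)$ along a sequence $\nu\to0$ there are monotone curves $X_i$ such that, for a.e. $t>0$,*
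$$\int\eta\big((v,u)(t)\,|\,U^X(t)\big)\,dx\le C\mathcal E,\qquad |X_i(t)-\sigma_it|\le C\big(\mathcal E+\sqrt{t\mathcal E}\big).$$
*If $\mathcal E=0$, the whole family converges in distributions to the Riemann solution.*

To our knowledge, all three results are new for every $\gamma>1$ as soon as a shock is present. We do not treat strong shocks. Obstructions to weighted contraction for very strong shocks, for the viscosity $\gamma v^{-\gamma}$, are given in [4].

### Method

We adapt an idea of Kang, Kwon and Shim [12], who study a scalar law with cubic flux. They choose the weight so that the full nonlinear entropy production splits *exactly* into a quadratic form and remainders of a good sign. One inequality in the profile coordinate then controls the quadratic form with a strict gap, and the gap absorbs perturbations of the coefficients. The general framework of weights and shifts is that of [13, 14].

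For (1.1) we find such a splitting in the variable $r=p(v)/\tilde p$, with the weight $\tilde p^{-4/3}$. The difficulty with constant viscosity is that the dissipation is homogeneous of degree one in $r$, while the bad terms are quadratic. In our splitting the quadratic terms are divided by the speed of the shifted shock. We let this speed grow like the $L^2$ norm of $r$ across the layer, which restores degree one. The inequality that remains is the sharp $L^4$ Sobolev inequality on the sphere $\mathbb S^2$.

## 2. The entropy identity

Throughout, $P=p(v)$ and $\Theta(r)=r-1-\ln r$. Note that $\Theta(r)\ge(\sqrt r-1)^2$.

Let $V>0$, $H$ and $a>0$ be functions of $(t,x)$, smooth in $x$ and $C^1$ in $t$. Set
$$\pi=p(V),\quad b=a\pi,\quad r=P/\pi,\quad w=P-\pi,\quad\psi=h-H,\quad W=H+(\ln V)_x,$$
and $\eta=\eta(U|(V,H))$. Since $u-W=\psi-\gamma^{-1}(\ln r)_x$, we may define
$$F=aw(u-W)+\frac{b_x}\gamma\Theta(r)=aw\psi-\frac b\gamma\Theta(r)_x+\frac{b_x}\gamma\Theta(r). \tag{2.1}$$

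**Lemma 4.** *We have $(a\eta)_t+F_x=\mathcal S$, where*
$$\mathcal S=a_t\eta+a_xw\psi-a\psi(H_t+\pi_x)-awW_x+ap'(V)(v-V)V_t-\frac{4b}\gamma(\sqrt r)_x^2+\frac{b_{xx}}\gamma\Theta(r). \tag{2.2}$$

*Proof.* From $v_t=u_x$ and $h_t=-P_x$,
$$\eta_t=-\psi(w_x+\pi_x+H_t)-wu_x+p'(V)(v-V)V_t .$$
Moreover,
$$\big(aw(u-W)\big)_x=aw(u_x-W_x)+(aw)_x\psi-\gamma^{-1}(aw)_x(\ln r)_x .$$
As $aw=b(r-1)$, we have $(aw)_x(\ln r)_x=4b(\sqrt r)_x^2+b_x\Theta(r)_x$. Combining these identities gives (2.2). ∎

In our applications $w$ and $u-W$ belong to $H^1$ on the region of integration. The identity can therefore be integrated in $x$ with no contribution from infinity.

### The shock profile

The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two families, so we consider a 2-shock. Then $\sigma>0$ and $v_-<v_+$. Put $p_\pm=p(v_\pm)$ and $K=(p_--p_+)/\sigma$. The Rankine–Hugoniot relation reads $K=\sigma(v_+-v_-)$, and the profile solves
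$$\tilde u'=-\sigma\tilde v',\qquad\sigma\tilde h'=\tilde p',\qquad\frac{\tilde v'}{\tilde v}=\frac{p_--\tilde p}\sigma-\sigma(\tilde v-v_-).$$
Define the profile coordinate $z\in(0,1)$ by $\tilde p=p_-(1-\varepsilon z)$. Then
$$\tilde v=v_-+(v_+-v_-)\zeta(z),\qquad\zeta(z)=\frac{(1-\varepsilon z)^{-1/\gamma}-1}{(1-\varepsilon)^{-1/\gamma}-1},$$
and the profile equation becomes
$$z'=Kj(z),\qquad j(z)=\gamma(1-\varepsilon z)\,\frac{z-\zeta(z)}\varepsilon .$$
In particular $z$ is increasing, and the profile and its derivatives converge exponentially at $\pm\infty$.

Until the end of Section 3 we assume $\varepsilon\le\frac12$, and the constants in $C$ and $O(\cdot)$ depend only on $\gamma$. We have $\zeta(0)=0$, $\zeta(1)=1$ and
$$\zeta_z=1+O(\varepsilon),\qquad \zeta_{zz}=(1+\gamma^{-1})\,\varepsilon\,(1+O(\varepsilon)).$$
Hence
$$j(z)=\frac{\gamma+1}2\,z(1-z)\,(1+O(\varepsilon)),\qquad|j_z|\le C. \tag{2.3}$$
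For the weight of Theorem 1, $b=p_-B$ with $B=(1-\varepsilon z)^{-1/3}$. Since $b''=p_-Kz'\,(jB_z)_z$,
$$1\le B\le1+C\varepsilon,\qquad|b''|\le C\varepsilon\,p_-Kz'. \tag{2.4}$$

Now take $(V,H,a)=(\tilde v,\tilde h,a)(x-X(t))$ with $\dot X=\sigma\lambda(t)$. All profile functions are evaluated at $x-X(t)$. Put
$$y=r-1,\qquad\mu=\lambda-1,\qquad\Psi=\frac{\sigma\psi}{\tilde p},\qquad N(r)=\int_1^r\frac{4s-1}3\,s^{-1-1/\gamma}\,ds .$$
We claim that
$$\mathcal S=Kbz'\Big\{\Psi\big(\tfrac43y-\mu\big)-\tfrac23\lambda\Psi^2+\zeta_z\big(y-\lambda N(r)\big)\Big\}-\frac{4b}\gamma(\sqrt r)_x^2+\frac{b''}\gamma\Theta(r). \tag{2.5}$$
Indeed, $W=\tilde u$, $\tilde p'=-\sigma Kz'$, $\sigma\tilde v'=K\zeta_zz'$, and $a'=-\frac43a\tilde p'/\tilde p=\frac43\gamma a\tilde v'/\tilde v$. So the terms of (2.2) are
$$a'w\psi=\tfrac43Kbz'\,y\Psi,\qquad-a\psi(H_t+\pi_x)=-Kbz'\mu\Psi,$$
$$-\tfrac12\sigma\lambda a'\psi^2=-\tfrac23Kbz'\lambda\Psi^2,\qquad-awW_x=Kbz'\zeta_zy,$$
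$$-\sigma\lambda\big[a'Q(v|V)+ap'(V)(v-V)\tilde v'\big]=-Kbz'\zeta_z\,\lambda N(r).$$
The last line uses $v=Vr^{-1/\gamma}$, which gives
$$Q(v|V)=\frac{\pi V}\gamma\int_1^r(s-1)s^{-1-1/\gamma}ds,\qquad p'(V)(v-V)=\pi\int_1^rs^{-1-1/\gamma}ds .$$

## 3. The exact decomposition and the proof of Theorem 1

Set
$$k=2+\frac1\gamma\in(2,3],\qquad d=2+\frac r\gamma,\qquad\hat N(r)=\frac{ky}d .$$

**Lemma 5.** *For all $r>0$ and $\lambda>0$,*
$$y-\lambda N(r)=\frac{(y-\mu)(y/\gamma-k\mu)}{2\lambda}-\frac{r(d-k\lambda)^2}{2\lambda d}-\lambda\big(N-\hat N\big)(r). \tag{3.1}$$
*Moreover $N\ge\hat N\ge-k/2$, and*
$$\Theta(r)\le C\big(N-\hat N\big)(r)+C\,\frac{y^2+\mu^2}\lambda . \tag{3.2}$$

*Proof.* We have $y-\mu=r-\lambda$, $y/\gamma-k\mu=d-k\lambda$ and $d+2y=kr$. Therefore
$$(r-\lambda)(d-k\lambda)-2\lambda(y-\lambda\hat N)=rd-2kr\lambda+\frac{k^2r\lambda^2}d=\frac{r(d-k\lambda)^2}d ,$$
which is (3.1).

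Next, $\hat N'=k^2/d^2>0$, so $\hat N\ge\hat N(0)=-k/2$. For $r\le\frac14$ we have $N'\le0<\hat N'$. For $r>\frac14$ let $g=\ln(N'/\hat N')$. Then $g(1)=0$ and, because $\gamma\ge1$,
$$\gamma rg'=\frac\gamma{4r-1}+\frac{2\gamma r}{2\gamma+r}-1\ \ge\ \frac1{4r-1}+\frac{2r}{2+r}-1=\frac{4(r-1)^2}{(4r-1)(r+2)}\ge0 .$$
Thus $N'\le\hat N'$ on $(0,1]$ and $N'\ge\hat N'$ on $[1,\infty)$. Since $N(1)=\hat N(1)=0$, we get $N\ge\hat N$.

As $r\to0$ we have $N(r)\sim\frac\gamma3r^{-1/\gamma}$. So $\Theta\le N-\hat N$ on some interval $(0,r_0]$, with $r_0=r_0(\gamma)$. On $[r_0,\infty)$ we have $\Theta\le C(\sqrt r-1)^2\le C\min(y^2,|y|)$. If $\lambda\le2$, then $y^2\le2y^2/\lambda$. If $\lambda>2$, then $|y|\le2|y|\mu/\lambda\le(y^2+\mu^2)/\lambda$. This proves (3.2). ∎

Completing the square in $\Psi$ gives
$$\Psi\big(\tfrac43y-\mu\big)-\tfrac23\lambda\Psi^2\le\frac{\frac34(\frac43y-\mu)^2}{2\lambda}.$$
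Adding the quadratic term of (3.1), we arrive at the form
$$q(y,\mu)=\tfrac34\big(\tfrac43y-\mu\big)^2+(y-\mu)\big(\tfrac y\gamma-k\mu\big)=\big(k-\tfrac23\big)y^2-2ky\mu+\big(k+\tfrac34\big)\mu^2 .$$

Let $\lambda\ge\frac14$ and insert (3.1) in (2.5). Replacing $B$ and $B\zeta_z$ by $1$ in front of the quadratic terms costs at most $C\varepsilon(y^2+\mu^2)/\lambda$. Estimate $b''\Theta$ by (2.4) and (3.2). For small $\varepsilon$, the resulting term $C\varepsilon(N-\hat N)$ is absorbed by $-B\zeta_z\lambda(N-\hat N)$. We obtain the pointwise bound
$$\mathcal S\le p_-\Big[K\,\Gamma(r,\lambda)\,z'-\frac4\gamma(\sqrt r)_x^2\Big],\qquad\Gamma(r,\lambda):=\frac{q(y,\mu)+C_1\varepsilon(y^2+\mu^2)}{2\lambda}, \tag{3.3}$$
with $C_1=C_1(\gamma)$. It holds for all $r>0$, all $\psi\in\mathbb R$ and all $\lambda\ge\frac14$.

We now use the sharp Sobolev inequality on $\mathbb S^2$ with its uniform probability measure [1, 2, 3] (see also [8, §1]):
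$$\|\phi\|_{L^4}^2-\|\phi\|_{L^2}^2\le\|\nabla\phi\|_{L^2}^2,\qquad\phi\in H^1(\mathbb S^2).$$
The variable $z=(1+x_3)/2$ is uniformly distributed on $(0,1)$, and $|\nabla\phi|^2=z(1-z)\phi_z^2$ for functions of $z$. Hence, for bounded $r\ge0$ with $\sqrt r\in H^1_{\rm loc}(0,1)$,
$$\Big(\int_0^1r^2dz\Big)^{1/2}-\int_0^1r\,dz\le I:=\int_0^1z(1-z)(\sqrt r)_z^2\,dz . \tag{3.4}$$

**Proposition 6.** *There is $\varepsilon_0(\gamma)>0$ such that, for $\varepsilon\le\varepsilon_0$, the bound (3.3) and the following statement hold. Let $r:\mathbb R\to(0,\infty)$ be bounded with $(\sqrt r)_x\in L^2$. Let $X\in\mathbb R$, and put*
$$R=\Big(\int r(x)^2z'(x-X)\,dx\Big)^{1/2},\qquad\lambda=\frac{1+3R}4 . \tag{3.5}$$
*Then, with $c=c(\gamma,K)>0$,*
$$K\int\Gamma(r,\lambda)\,z'(x-X)\,dx-\frac4\gamma\int(\sqrt r)_x^2\,dx\le-c\Big[\frac{(\lambda-1)^2}\lambda+\int(\sqrt r)_x^2\,dx\Big].$$

*Proof.* Use $z=z(x-X)$ as the variable, and put $e=R-\int_0^1r\,dz$. By Cauchy–Schwarz and (3.4), $0\le e\le I$. Since $R-1=\frac43\mu$,
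$$\int_0^1y\,dz=\tfrac43\mu-e,\qquad\int_0^1y^2dz=\tfrac{16}9\mu^2+2e .$$
Using $k\le3$, we find
$$\int_0^1q\,dz=\Big(\frac k9-\frac{47}{108}\Big)\mu^2+2e\Big(k\lambda-\frac23\Big)\le2k\lambda e-\frac{\mu^2}{10}.$$
Also $\int_0^1(y^2+\mu^2)\,dz\le3\mu^2+8\lambda e$, because $\lambda\ge\frac14$. Hence
$$\int_0^1\Gamma\,dz\le(k+4C_1\varepsilon)\,I-\Big(\frac1{20}-2C_1\varepsilon\Big)\frac{\mu^2}\lambda .$$
On the other hand, by (2.3),
$$\frac4\gamma\int(\sqrt r)_x^2\,dx=\frac{4K}\gamma\int_0^1j\,(\sqrt r)_z^2\,dz\ge K\Big(2+\frac2\gamma\Big)(1-C\varepsilon)\,I .$$
The strict gap $k=2+\frac1\gamma<2+\frac2\gamma$ gives the claim for $\varepsilon\le\varepsilon_0(\gamma)$. ∎

**Proof of Theorem 1.** Define $X$ by $X(0)=0$ and $\dot X=\sigma\lambda$, where $\lambda$ is given by (3.5) with $r=P(t,x)/\tilde p(x-X)$.

On compact subintervals of $[0,T_*)$, the pressure $P$ is bounded above and away from zero, and is continuous in $t$ with values in $L^\infty$. So $\lambda$ is continuous in $t$, and bounded and Lipschitz in $X$. The equation therefore has a unique $C^1$ solution on $[0,T_*)$.

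Integrate Lemma 4 in $x$ and apply (3.3) and Proposition 6. This gives the inequality on $[0,T_*)$. Section 5 shows that $T_*=\infty$. ∎

## 4. Two waves: proof of Theorem 2(a)

In this section $t<T_*$, and constants depend only on $\gamma$ and $U_\pm$. We start the two waves at distance
$$L=L_0+E_0$$
from the origin, where the constant $L_0\ge2$ is chosen at the end. We then glue their entropies on $J=[-1,1]$.

For $V,V'$ in a compact subset of $(0,\infty)$ and all $v>0$,
$$Q(v|V)\ge c\min\big(|v-V|^2,|v-V|\big),\qquad Q(v|V)\le C\big(Q(v|V')+|V-V'|^2\big). \tag{4.1}$$
The first bound follows from convexity. The second follows from the first and the identity
$$Q(v|V)=Q(v|V')+Q(V'|V)+(p(V)-p(V'))(v-V').$$

### The reference waves

We define $U_2=(V_2,H_2)$ and $a_2$. The 1-wave is defined by reflection. The quantities of Section 2 associated with the $i$-th wave carry the index $i$.

*If the 2-wave is a shock,* let $(V_2,H_2,a_2)=(\tilde v,\tilde h,a)(x-X_2(t))$, with $U_m$ in the role of $U_-$. Set $X_2(0)=L$ and $\dot X_2=\sigma_2\lambda_2$, where $\lambda_2$ is given by (3.5) for the function
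$$\hat r_2(t,x)=r_2\big(t,\max(x,1)\big).$$
This equation is solvable as before. Since $\lambda_2\ge\frac14$, we have $X_2(t)\ge L+\sigma_2t/4$, whatever the size of the solution.

*If the 2-wave is a rarefaction,* we use the smooth approximation of [19]. Let $\Lambda=\sqrt{-p'}$, $\Lambda_m=\Lambda(v_m)$ and $\Lambda_+=\Lambda(v_+)\ge\Lambda_m$. Solve
$$\beta_t+\beta\beta_x=0,\qquad\beta(0,x)=\beta_0(x)=\frac{\Lambda_++\Lambda_m}2+\frac{\Lambda_+-\Lambda_m}2\tanh\big(\kappa(x-L)\big),$$
where $0<\kappa\le1$. Set
$$V_2=\Lambda^{-1}(\beta),\qquad H_2=u_m-\int_{v_m}^{V_2}\Lambda(s)\,ds,\qquad a_2=1 .$$
Then $V_{2,t}=H_{2,x}$, $H_{2,t}+\pi_{2,x}=0$ and $H_{2,x}\ge c\beta_x\ge0$.

Along characteristics, $\beta_x=\beta_0'/(1+t\beta_0')$ and $\beta_{xx}=\beta_0''/(1+t\beta_0')^3$. Hence $\beta_x\le\min(C\kappa,1/t)$ and $|\beta_{xx}|\le2\kappa\beta_x$. Also $\beta_x$ is unimodal, so $\|\beta_{xx}\|_1=2\|\beta_x\|_\infty$. It follows, with $C$ independent of $\kappa$, that
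$$|\pi_{2,xx}|+|(\ln V_2)_{xx}|\le C\kappa H_{2,x},\qquad\|(\ln V_2)_{xx}\|_1\le\frac C{1+t}.$$
Dropping the index, (2.2) becomes
$$\mathcal S=-\pi H_x\big[r-1+\gamma(r^{-1/\gamma}-1)\big]-\pi(r-1)(\ln V)_{xx}-\frac{4\pi}\gamma(\sqrt r)_x^2+\frac{\pi_{xx}}\gamma\Theta(r).$$
The bracket is at least $\Theta(r)$, and $|r-1|\le\Theta(r)+2|\sqrt r-1|$. We fix $\kappa$ so small that the multiples of $\Theta$ are absorbed. Then
$$\mathcal S_2\le-c(\sqrt{r_2})_x^2+C\,|(\ln V_2)_{xx}|\,|\sqrt{r_2}-1| . \tag{4.2}$$

In both cases the wave moves away from $J$ at a speed bounded below. So there is $c_0>0$ such that, with $\omega(t)=e^{-c_0(L+t)}$,
$$(V_i,H_i,a_i)-(v_m,u_m,1)=O(\omega)\quad\text{in }C^2(J). \tag{4.3}$$
For a 2-shock we also have $z(x-X_2)+z'(x-X_2)\le C\omega$ for $x\le1$.

### The glued functional

Let $\chi_2$ be smooth with $0\le\chi_2\le1$, $\chi_2=0$ for $x\le-1$ and $\chi_2=1$ for $x\ge1$. Let $\chi_1=1-\chi_2$. Define
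$$E=1+\sum_i\int\chi_ia_i\,\eta(U|U_i)\,dx,\qquad\bar U=(\bar V,\bar H)=\sum_i\chi_iU_i,\qquad f=\sqrt{P/p(\bar V)},$$
$$D=\int f_x^2\,dx,\qquad\mathcal D=D+\sum_{\rm shocks}\frac{(\lambda_i-1)^2}{\lambda_i},\qquad M=\|f-1\|_\infty .$$

By (4.1), $\int\eta(U|\bar U)\,dx\le CE$ and $\int\min(|f-1|,1)^2dx\le CE$. Since $f\to1$ at infinity,
$$\tfrac12\min(M,M^2)\le\int_0^M\min(s,1)\,ds\le\int\min(|f-1|,1)\,|f_x|\,dx\le C\sqrt{ED}. \tag{4.4}$$
In particular,
$$\sup_xP\le CE(1+D),\qquad\lambda_i\le2+\mathcal D . \tag{4.5}$$

Call a quantity *negligible* if it is bounded by $C\omega E^2(1+\mathcal D)$. We have $\int_J(|h|+v)\,dx\le CE$ and $|\ln v|\le v+P$. So (4.5) shows that
$$\omega\int_J\Big[(1+|h|)\Big(1+P+\sum_{\rm shocks}\lambda_i\Big)+|\ln v|\Big]dx\quad\text{is negligible.} \tag{4.6}$$

By Lemma 4,
$$E'=\int\chi_2'\,(F_2-F_1)\,dx+\sum_i\int\chi_i\mathcal S_i\,dx .$$
We estimate these terms in turn.

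*The flux term.* By the second form of (2.1) and an integration by parts,
$$\int\chi_2'F_i\,dx=\int_J\Big[\chi_2'a_i(P-\pi_i)(h-H_i)+\frac{(\chi_2'b_i)_x+\chi_2'b_{i,x}}\gamma\,\Theta(P/\pi_i)\Big]dx .$$
By (4.3) and (4.6), replacing $(V_i,H_i,a_i)$ by $(v_m,u_m,1)$ changes this integral by a negligible amount. The result is the same for $i=1$ and $i=2$. So the flux term is negligible.

*A shock.* On $J$ we use (2.5), with $-N\le k/2$ and $z'+|b''|\le C\omega$. By (4.6),
$$\int_J\chi_2\mathcal S_2\,dx\le-c\int_J\chi_2(\sqrt{r_2})_x^2\,dx+\text{negligible}.$$
On $(1,\infty)$ we use (3.3), where $r_2=\hat r_2$. Since $q\ge-C\mu^2$ and $\lambda_2\ge\frac14$, we have $\Gamma\ge-C\lambda_2$. Thus
$$-\int_{-\infty}^1\Gamma(\hat r_2,\lambda_2)\,z'\,dx\le C\lambda_2\omega,$$
and the integral of $\Gamma(\hat r_2,\lambda_2)z'$ can be extended to $\mathbb R$ at negligible cost. Proposition 6, applied to $\hat r_2$, now gives
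$$\int\chi_2\mathcal S_2\,dx\le-c\,\frac{(\lambda_2-1)^2}{\lambda_2}-c\int\chi_2(\sqrt{r_2})_x^2\,dx+\text{negligible}.$$

*A rarefaction.* For $x\ge1$ we have $\sqrt{r_2}=f$. So (4.2) and (4.3) give
$$\int\chi_2\mathcal S_2\,dx\le-c\int\chi_2(\sqrt{r_2})_x^2\,dx+\frac{CM}{1+t}+\text{negligible}.$$
By (4.4), $M\le C(ED)^{1/4}+C(ED)^{1/2}$. Young's inequality and $E\ge1$ give, for every $\delta>0$,
$$\frac M{1+t}\le\delta D+C_\delta(1+t)^{-4/3}E .$$

*The dissipation.* On $J$ we have $f=\sqrt{r_i}\,\sqrt{\pi_i/p(\bar V)}$. The second factor is bounded and its $x$-derivative is $O(\omega)$. Hence
$$D\le C\sum_i\int\chi_i(\sqrt{r_i})_x^2\,dx+\text{negligible}.$$

The estimates for the 1-wave are the same. Altogether, for some $c_1>0$,
$$E'+2c_1\mathcal D\le C(1+t)^{-4/3}E+Ce^{-c_0(L+t)}E^2(1+\mathcal D). \tag{4.7}$$

### Closing the estimate

Separating the waves costs only a linear amount of entropy: by (4.1), $E(0)\le C(E_0+L)\le CL$.

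Let $A$ be a constant, and suppose that $CA^2L^2e^{-c_0L}\le c_1$, with $C$ as in (4.7). As long as $E\le AL$,
$$E'+c_1\mathcal D\le C(1+t)^{-4/3}E+c_1e^{-c_0t}.$$
Gronwall's lemma gives $E(t)+c_1\int_0^t\mathcal D\le C_2L$, with $C_2$ independent of $A$ and $L$. Take $A=2C_2$. Then take $L_0$ so large that $CA^2L^2e^{-c_0L}\le c_1$ for all $L\ge L_0$. By continuity,
$$\sup_{t<T_*}E(t)+\int_0^{T_*}\mathcal D\,dt\le CL\le C(1+E_0). \tag{4.8}$$

Next, $\|\bar U(t)-U^X(t)\|_2^2\le CL$. For a shock this follows from the exponential tails. For a rarefaction it follows from the $L^1$ contraction for Burgers' equation, which keeps $\beta(t)$ within $L^1$ distance $CL$ of the centered fan. With (4.1) and (4.8), this proves the first bound in (a).

For the second bound, put $\delta_i=(\lambda_i-1)^2/\lambda_i$. Then $\lambda_i\le2+\delta_i$, so
$$|\lambda_i-1|=\sqrt{\lambda_i\delta_i}\le\mathcal D+\sqrt{2\mathcal D}.$$
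Integrate in time, and use $|X_i(0)|=L$ and (4.8). This proves (a) on $[0,T_*)$. ∎

## 5. Pointwise bounds and convergence: proof of Theorem 2(b)

Constants may now depend on the data. By (4.8), $E$ is bounded and $\mathcal D\in L^1(0,T_*)$.

**Lemma 7.** *Let $t_0<T_*$ and $T>0$, and suppose $\|(\ln v)_x(t_0)\|_2\le A$. Put $(\hat v,\hat u)=\bar U(t_0)$. On $[t_0,t_0+T]\cap[0,T_*)$,*
$$\|\ln v\|_\infty+\|v-\hat v\|_{H^1}+\|u-\hat u\|_2+\int_{t_0}^t\|u_x\|_2^2\,ds\le C, \tag{5.1}$$
$$\frac d{dt}\|u_x\|_2^2+c\|u_{xx}\|_2^2\le C\big(1+\|u_x\|_2^2\big). \tag{5.2}$$
*The constants depend on $A$ and $T$, but not on $t_0$.*

*Proof.* The derivatives $\hat v_x$ and $\hat u_x$ are bounded in $L^1\cap L^\infty$ uniformly in $t_0$. Since $\|\bar U_t\|_2\le C(1+\mathcal D)$ and $\|h-\bar H\|_2\le C$, we have $\|h-\hat u\|_2\le C$ on the given interval. By (4.5), the integral of $\sup_xP$ over this interval is bounded.

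The energy identity for (1.1) reads
$$\frac d{dt}\int\Big[\frac{(u-\hat u)^2}2+Q(v|\hat v)\Big]dx+\int\frac{u_x^2}v\,dx=\int\Big[\frac{u_x\hat u_x}v-(P-p(\hat v))\hat u_x-(u-\hat u)\,p(\hat v)_x\Big]dx .$$
As $1/v\le1+P$, the right side is at most
$$\frac12\int\frac{u_x^2}v\,dx+C\big(1+\sup_xP\big)+\|u-\hat u\|_2^2 .$$
At time $t_0$, the function $u-\hat u=h-\hat u+(\ln v)_x$ is bounded in $L^2$. Gronwall's lemma therefore bounds $\|u-\hat u\|_2$, $\int Q(v|\hat v)\,dx$ and $\iint u_x^2/v$. It follows that $\|(\ln v)_x\|_2=\|u-h\|_2\le C$.

The set $\{|\ln(v/\hat v)|>1\}$ has measure at most $C\int Q(v|\hat v)\,dx\le C$. So every point lies within a bounded distance of a point where $|\ln v|\le C$. Cauchy–Schwarz gives $\|\ln v\|_\infty\le C$, and (5.1) follows.

Finally, multiply the momentum equation by $-u_{xx}$:
$$\frac12\frac d{dt}\|u_x\|_2^2+\int\frac{u_{xx}^2}v\,dx=\int\Big(P_x+\frac{u_xv_x}{v^2}\Big)u_{xx}\,dx\le C\big(1+\|u_x\|_\infty\big)\|u_{xx}\|_2 .$$
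The bound $\|u_x\|_\infty^2\le2\|u_x\|_2\|u_{xx}\|_2$ and Young's inequality give (5.2). ∎

**Global existence.** Lemma 7 with $t_0=0$ excludes blow-up in finite time, so $T_*=\infty$. This completes the proofs of Theorem 1 and Theorem 2(a).

**Uniform bounds.** We have $D\in L^1(0,\infty)$. So by (4.4), for every large $t$ there is $t_0\in[t-2,t-1]$ with $D(t_0)\le1$ and $M(t_0)\le\frac12$. At that time
$$(\ln v)_x=(\ln\bar V)_x-\frac2\gamma\,\frac{f_x}f$$
is bounded in $L^2$ by a fixed constant.

Apply Lemma 7 with $T=3$. By (5.1) there is $t_1\in[t_0,t_0+1]$ with $\|u_x(t_1)\|_2\le C$. Integrate (5.2) from $t_1$ to $t+1$ and use the momentum equation. Bounded times are covered by $t_0=0$. We obtain, for all $t\ge0$,
$$\|\ln v(t)\|_\infty+\|(v_x,u_x)(t)\|_2+\|(u-\bar H)(t)\|_2+\int_t^{t+1}\|u_t\|_2^2\,ds\le C .$$
By $v_t=u_x$ and the inequality $\|g\|_\infty^2\le2\|g\|_2\|g_x\|_2$,
$$\|(v,u)(t)-(v,u)(s)\|_\infty\le C|t-s|^{1/4}\qquad\text{for }|t-s|\le1. \tag{5.3}$$
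Since $v$ is bounded away from zero, the $\lambda_i$ are bounded. So the reference waves are uniformly Lipschitz in time.

**Convergence of $v$.** Now $M$ is bounded, so (4.4) gives $\|v-\bar V\|_\infty^4\le CM^4\le CD$. The function $t\mapsto\|v-\bar V\|_\infty^4$ is integrable and uniformly continuous, so it tends to $0$. Then $\hat r_i\to1$ uniformly. Hence $\lambda_i\to1$, that is, $\dot X_i\to\sigma_i$.

**Convergence of $u$.** Let $\bar u_i=\tilde u(x-X_i)$ for a shock and $\bar u_i=H_i$ for a rarefaction. Put $\bar u=\sum_i\chi_i\bar u_i$ and $\vartheta=u-\bar u$. Then $\vartheta$ is bounded in $L^2$ and satisfies the Hölder bound in (5.3). Moreover,
$$\vartheta_x=(v-\bar V)_t+\rho,\qquad\rho=\sum_{\rm shocks}\chi_i\sigma_i(1-\lambda_i)V_{i,x}-\chi_2'(\bar u_2-\bar u_1),$$
and $\|\rho(t)\|_\infty\to0$.

Fix $\tau\in(0,1]$ and $n\ge1$. Given $(t,x)$, choose $x'\in[x,x+n]$ with $|\vartheta(t,x')|\le Cn^{-1/2}$. Integrating the last identity over $[t,t+\tau]\times[x,x']$ gives
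$$|\vartheta(t,x)|\le Cn^{-1/2}+C\tau^{1/4}+n\sup_{s\ge t}\Big(\frac2\tau\|(v-\bar V)(s)\|_\infty+\|\rho(s)\|_\infty\Big).$$
Let $t\to\infty$, and then $\tau\to0$ and $n\to\infty$. This shows that $\|\vartheta(t)\|_\infty\to0$.

It remains to compare $(\bar V,\bar u)$ with $\mathcal W_1+\mathcal W_2-U_m$. The difference between $\beta(t)$ and the centered fan is bounded in $L^1$ and has Lipschitz constant $O(1/t)$, so it tends to zero uniformly. Also, $\mathcal W_2\to U_m$ uniformly on $x\le1$, and $\mathcal W_1\to U_m$ uniformly on $x\ge-1$. Hence $(\bar V,\bar u)-(\mathcal W_1+\mathcal W_2-U_m)\to0$ uniformly. ∎

## 6. Proof of Corollary 3

The function $(v^\nu,u^\nu)(\nu t,\nu x)$ solves (1.1) with viscosity $1$. Put
$$\mathcal E_\nu=\nu+\int\eta\big((v^\nu,h^\nu)(0)\,|\,U^0\big)\,dx .$$
After rescaling, Theorem 2(a) gives monotone curves $X_i^\nu$ with $X_i^\nu(t)/\sigma_i\ge t/4$ and
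$$\int\eta\big((v^\nu,h^\nu)(t)\,|\,U^{X^\nu}(t)\big)\,dx\le C\mathcal E_\nu,\qquad|X_i^\nu(t)-\sigma_it|\le C\big(\mathcal E_\nu+\sqrt{t\mathcal E_\nu}\big). \tag{6.1}$$

Since $v+|\ln v|\le C(1+Q(v|V))$, the functions $v^\nu$, $\ln v^\nu$ and $h^\nu$ are bounded in $L^1_{\rm loc}$. Hence $u^\nu-h^\nu=\nu(\ln v^\nu)_x\to0$ in distributions.

If $\mathcal E=0$, then (6.1) and (4.1) show that $(v^\nu,h^\nu)$ converges to the Riemann solution in $L^1_{\rm loc}$. This proves the last assertion.

In general, Helly's theorem gives a subsequence along which $X_i^\nu\to X_i$ pointwise, and the bound on $X_i$ follows from (6.1). We have
$$\|U^{X^\nu}(t)-U^X(t)\|_2^2\le C\sum_i|X_i^\nu(t)-X_i(t)| .$$
By (4.1) and dominated convergence, for every $0\le\varphi\in C_c(0,\infty)$,
$$\limsup_{\nu\to0}\iint\varphi(t)\,\eta\big((v^\nu,h^\nu)\,|\,U^X\big)\,dx\,dt\le C\mathcal E\int\varphi\,dt .$$
The function $U^X$ is continuous on an open set of full measure. On that set the integrand is nonnegative, continuous in $(t,x)$ and convex in $(v,h)$, and $(v^\nu,h^\nu)\to(v,u)$ weakly as measures. By lower semicontinuity of convex integrals, the same bound holds for $(v,u)$. Since $\varphi$ is arbitrary, the estimate holds for a.e. $t$. ∎
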